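\documentclass[reqno,11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\Low}{Low}
\DeclareMathOperator{\High}{High}
\DeclareMathOperator{\Side}{Side}
\newcommand{\eps}{\varepsilon}

\title{On the online chain partitioning game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A partially ordered set of width $w$ is revealed one point at a time, and every point has to be assigned to a chain on arrival. Let $\val(w)$ denote the number of chains that the best online algorithm needs in the worst case. Szemer\'edi's lower bound $\binom{w+1}{2}$ dates from the 1980s and has since been improved only by a factor of $2-o(1)$, while the best known upper bound is $w^{O(\log\log w)}$.

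We prove that quadratically many chains do not suffice: $\val(w)=\Omega(w^{2.179})$. This holds even for posets of dimension two, and even for randomized algorithms against an oblivious adversary. We also show that if the poset is revealed together with a realizer of $d\geq 2$ linear orders, then $O(w^2)$ chains suffice only for $d=2$. The proof nests a strategy that gains a constant factor into itself at many scales.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The value of the game}

Two players, whom we call \emph{Builder} and \emph{Painter}, fix an integer $w\geq 1$ and then grow a colored poset, starting from the empty one. In every round Builder adds a point and declares which of the earlier points lie below it and which lie above it. He has to keep the \emph{width} of the poset, i.e., the size of its largest antichain, at most $w$. Painter answers by giving the new point a color, which she may never change, and she has to make sure that every color class is a chain. She wants to use few colors, and Builder wants to make her use many. This is the \emph{chain partitioning game with width restriction $w$}, and its \emph{value} is
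\begin{equation*}
  \val(w):=\min\{k \mid \text{Painter has a strategy that never uses more than $k$ colors}\} \enspace.
\end{equation*}

If Painter saw the final poset in advance, then $w$ colors would suffice by Dilworth's theorem~\cite{dilworth}. Determining how many she needs online is a classical open problem, surveyed in~\cite{survey}. To our knowledge, the best bounds so far are the following.

\begin{theorem}[\cite{survey,bk-loglog}] \label{thm:known}
We have $(2-o(1))\binom{w+1}{2}\leq \val(w)\leq w^{O(\log\log w)}$.
\end{theorem}

In particular, it has been open whether $\val(w)=O(w^2)$, and even whether the lower bound is asymptotically exact.

\subsection{Background: earlier bounds}

The problem comes from computability theory. Kierstead~\cite{kierstead81} proved that $\val(w)$ is finite, and more precisely that $4w-3\leq\val(w)\leq(5^w-1)/4$. Felsner~\cite{felsner} showed that $\val(2)=5$. The upper bound was lowered to $w^{O(\log w)}$ by Bosek and Krawczyk~\cite{bk-subexp} (see~\cite{easy} for a simpler proof), who later reached the bound in Theorem~\ref{thm:known}.

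The lower bound has moved much less. Szemer\'edi proved that $\val(w)\geq\binom{w+1}{2}$, by an argument published in~\cite{kierstead86}. Bosek, Felsner, Kloch, Krawczyk, Matecki and Micek~\cite{survey} gained the factor $2-o(1)$ by combining his strategy with its mirror image.

\subsection{Posets of bounded dimension}

A \emph{realizer} of a poset is a family of linear orders on its points whose intersection is the poset. The \emph{dimension} is the smallest size of a realizer. In the \emph{game with $d$ orders}, Builder maintains linear orders $L_1,\ldots,L_d$, which Painter sees, and he moves by inserting a new point into each of them. The poset is their intersection. We write $\val_d(w)$ for the value of this game. Painter is free to ignore the orders, so $\val_d(w)\leq\val(w)$. The following upper bound is due to Kierstead, McNulty and Trotter, and the lower bound to Bir\'o and Curbelo.

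\begin{theorem}[\cite{kmt,biro-curbelo}] \label{thm:known-d}
For every fixed $d\geq 2$ we have
\begin{equation*}
  \Big(2-\frac{1}{d-1}-o(1)\Big)\binom{w+1}{2}\leq\val_d(w)\leq\binom{w+1}{2}^{d-1} \enspace.
\end{equation*}
\end{theorem}

Thus $\val_2(w)$ is quadratic, and Theorem~\ref{thm:known-d} leaves open whether the same is true for $d\geq 3$. Bir\'o and Curbelo also proved that the lower bound in Theorem~\ref{thm:known} holds for posets of dimension two when no realizer is shown.

\subsection{Our results}

We answer both questions in the negative. Our bounds also apply when Painter uses randomness and Builder has to fix all his moves before her coins are flipped.

\begin{theorem}[Main result] \label{thm:main}
We have
\begin{equation*}
  \val(w)\geq \tfrac{1}{186}\, w^{\log_8 93}=\Omega(w^{2.179}) \enspace.
\end{equation*}
More precisely, for every $w\geq 1$ and every deterministic or randomized Painter strategy, there is a poset of width at most $w$ and dimension at most two, with an order of presentation, on which the expected number of colors is at least $\frac{1}{186}w^{\log_8 93}$.
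\end{theorem}

The incomparability graphs of posets of dimension at most two are the permutation graphs. Hence the same bound holds for coloring permutation graphs of clique number at most $w$ online.

For the game with $d$ orders we obtain the exponents in Table~\ref{tab:exponents}.

\begin{table}[ht]
\centering
\begin{tabular}{|l||c|c|c|}\hline
$d$ & $3$ & $4$ & $\geq 5$ \\ \hline\hline
$\lambda_d$ & $86$ & $92$ & $93$ \\
$\log_8\lambda_d$ & $2.142\ldots$ & $2.174\ldots$ & $2.179\ldots$ \\ \hline
\end{tabular}
\medskip
\caption{The constants $\lambda_d$ and the resulting exponents.} \label{tab:exponents}
\end{table}

\begin{theorem} \label{thm:realizer}
For all $d\geq 3$ and $w\geq 1$ we have
\begin{equation*}
  \val_d(w)\geq \frac{1}{2\lambda_d}\,w^{\log_8\lambda_d} \enspace,
\end{equation*}
and the same bound holds for the expected number of colors of any randomized strategy on a suitable fixed input. In particular, for $d\geq 2$ we have $\val_d(w)=O(w^2)$ if and only if $d=2$.
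\end{theorem}

Both theorems come from an asymmetric version of the game, in which only the colors on a narrow part of the poset count. An \emph{up-set} is a set that contains all points lying above any of its points. Let $\val(w,u)$ be the largest $k$ such that, against every deterministic Painter and under width restriction $w$, Builder can reach a position in which some up-set of width at most $u$ carries $k$ colors. Then $\val(w,w)=\val(w)$. Szemer\'edi's strategy gives $\val(w,u)\geq w+(w-1)+\cdots+(w-u+1)$, which for fixed $u$ is linear in $w$ with slope $u$. We raise this slope to $u^{1.179\ldots}$.

\begin{theorem} \label{thm:asymmetric}
For all integers $t\geq 0$ and $j\geq 1$ we have $\val(j\cdot 8^t,8^t)\geq\big(j-\frac12\big)\cdot 93^t$.
\end{theorem}

We do not determine the order of magnitude of $\val(w)$. Whether it is bounded by a polynomial in $w$ remains open.

\subsection{About the proofs}

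Our plan is taken from work of M\"utze and Sp\"ohel~\cite{ms} on a different game, in which Painter avoids monochromatic paths and the natural lower bound is also quadratic. They pass to an asymmetric version whose value is linear in one parameter when the other is fixed. There they find a strategy that beats the natural slope by a constant factor. By nesting scaled copies of it, which they call bootstrapping, they multiply these gains and obtain an exponent larger than~$2$. We use this scheme, but none of their theorems.

In our game the constant gain is the factor $2-o(1)$ from~\cite{survey}. The difficulty is to nest it, because that argument changes the type of the object it works with. It starts from \emph{tops}, which are narrow up-sets with many colors. It produces a \emph{barrier}, which is a narrow set with many colors that lies beside a place where play can continue. Lemma~\ref{lemma:tops-to-barriers} is this argument, extended from chains to sets of larger width and using one linear order for each of Builder's options as in~\cite{biro-curbelo}.

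The new step is Lemma~\ref{lemma:barriers-to-tops}, which turns barriers back into tops without lowering the ratio of colors to width. It generalizes Szemer\'edi's argument. Where he presents a single point, we present an entire game that ends in a barrier. If the barrier shows a color that is missing from the top, then the whole game is added to the top. Otherwise play continues beside the barrier, which bans its colors at a small cost in width. Alternating the two lemmas multiplies the width by $8$ and the number of colors by $93>8^2$.

\subsection{Organization of this paper}

Section~\ref{sec:observations} introduces tops and barriers and records some simple facts. In Section~\ref{sec:recursion} we prove the two lemmas just described and combine them into a recursion. In Section~\ref{sec:analysis} we evaluate the recursion and deduce Theorems~\ref{thm:main}--\ref{thm:asymmetric}.

\section{Basic observations} \label{sec:observations}

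From now on we consider the game with $d\geq 2$ orders. A \emph{board} is a finite set with linear orders $L_1,\ldots,L_d$, viewed as the poset given by their intersection. For sets of points $A$ and $B$ we write $A<B$ if every point of $A$ is below every point of $B$. We call $A$ and $B$ \emph{incomparable} if every point of $A$ is incomparable to every point of $B$. Note that $A<B$ implies $\wid(A\cup B)=\max\{\wid(A),\wid(B)\}$.

Fix a Painter strategy, which may be randomized. The moves we prescribe for Builder will depend on this strategy, but never on the outcome of its coin flips. We therefore always have a fixed board with a random coloring. For sets $A,B$ of points already presented, let $\nu(A)$ be the expected number of colors that appear on $A$, and let $\nu(A\mid B)$ be the expected number of colors that appear on $A$ but not on $B$. These numbers do not change as play continues. For a deterministic strategy they are plain counts.

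\begin{lemma}[Counting colors] \label{lemma:counting}
Let $A_1,\ldots,A_m$ be pairwise incomparable sets, and let $B$ be any set of points. Then $\nu(A_1\cup\cdots\cup A_m)=\sum_{i}\nu(A_i)$, and there is an index $k$ with
\begin{equation*}
  \nu(A_k\cup B)\geq\Big(1-\frac1m\Big)\nu(B)+\frac1m\sum_{i=1}^m\nu(A_i) \enspace.
\end{equation*}
\end{lemma}

\begin{proof}
Color classes are chains, so no color appears on two of the sets $A_i$. This gives the first claim. It also shows that each color of $B$ appears on at most one $A_i$, so that $\sum_i\nu(A_i\cup B)\geq m\nu(B)+\sum_i\nu(A_i)-\nu(B)$. Dividing by $m$ gives the second claim.
\end{proof}

A \emph{slot} $z$ of a board $X$ consists of one position in each of the $d$ orders, where a position lies between two consecutive points or at an end. It splits $X$ into three sets. The set $\Low(z)$ contains the points that precede $z$ in all orders, $\High(z)$ contains those that follow $z$ in all orders, and $\Side(z)$ contains the rest. Builder \emph{plays a board $Y$ in the slot $z$} by presenting the points of $Y$ so that, in every order, they form a consecutive block at the position $z$.

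\begin{lemma}[Playing in a slot] \label{lemma:slot}
Suppose that $Y$ is played in a slot $z$ of $X$.
\begin{enumerate}[(i)]
\item We have $\Low(z)<Y<\High(z)$, and $Y$ is incomparable to $\Side(z)$.
\item We have $\wid(X\cup Y)\leq\max\{\wid(X),\ \wid(\Side(z))+\wid(Y)\}$.
\item Every slot $z'$ of $Y$ is also a slot of $X\cup Y$. Each of its three sets in $X\cup Y$ is the union of the corresponding set of $z$ in $X$ and the corresponding set of $z'$ in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each order, a point of $X$ precedes $z$ if and only if it precedes the whole block $Y$. This gives (i) and (iii). By (i), an antichain that meets $Y$ is contained in $\Side(z)\cup Y$, which gives (ii).
\end{proof}

Once the moves that built $X$ are fixed, Painter's replies to the points played in $z$ form a (possibly randomized) strategy for a new game that starts from the empty board. So whatever Builder can achieve against every strategy, he can also achieve inside any slot.

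We now define Builder's two kinds of targets. Let $w,u\geq 1$ be integers and let $c$ be a real number.
\begin{itemize}
\item A \emph{$(w,u,c)$-top} is a board of width at most $w$ together with a final segment $U$ of $L_1$ such that $\wid(U)\leq u$ and $\nu(U)\geq c$.
\item A \emph{$(w,u,c)$-barrier} is a board of width at most $w$ together with a slot $z$ such that $\wid(\Side(z))\leq u$ and $\nu(\Side(z))\geq c$, and all points of $\Side(z)$ precede $z$ in $L_1$.
\end{itemize}
We say that Builder \emph{can force} a $(w,u,c)$-top if, for every Painter strategy and every $\eps>0$, some finite sequence of moves produces a $(w,u,c-\eps)$-top. The same convention applies to barriers.

A final segment of $L_1$ is an up-set. Forcing a $(w,w,c)$-top just means forcing $c$ colors with width at most $w$, since $U$ may be the whole board. The game is invariant under permuting the $d$ orders and under reversing all of them. Hence if Builder can force a top, then he can force one with the same parameters in which any prescribed order takes the role of $L_1$. He can also force a \emph{bottom}, which is defined like a top but with an initial segment.

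\begin{lemma}[Nesting barriers] \label{lemma:nesting}
If Builder can force a $(ju,u,c_j)$-barrier for each $j=1,\ldots,K$, then he can force a $(Ku,Ku,c_1+\cdots+c_K)$-top.
\end{lemma}

\begin{proof}
Builder plays the barriers for $j=K,K-1,\ldots,1$, each in the slot of the previous one. The barrier with index $j$ is played in a slot whose side has width at most $(K-j)u$. By Lemma~\ref{lemma:slot} the board therefore has width at most $Ku$, and the sides of the $K$ individual barriers are pairwise incomparable. By Lemma~\ref{lemma:counting} their numbers of colors add up.
\end{proof}

\section{A general recursion} \label{sec:recursion}

\subsection{A recursion along scales}

Fix an integer $K\geq 2$, the ratio between consecutive scales. For real numbers $r,f\geq 0$ and integers $j\geq 1$ define
\begin{subequations} \label{eq:recursion}
\begin{align}
  s_j(r,f)&:=(j-1)r+f \enspace, \\
  v_j(r,f)&:=\max_{1\leq m\leq\min\{j,d-1\}}\bigg(s_j(r,f)+\frac1m\sum_{i=1}^{m-1}s_{j-i}(r,f)\bigg) \enspace. \label{eq:v}
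\end{align}
Put $r_0:=f_0:=1$, and for $t\geq 0$ let
\begin{equation} \label{eq:step}
  r_{t+1}:=K\cdot v_K(r_t,f_t) \enspace, \qquad f_{t+1}:=\sum_{j=1}^K v_j(r_t,f_t) \enspace.
\end{equation}
\end{subequations}
Informally, Builder forces $f_t$ colors with width $K^t$, and every further $K^t$ units of width let him put $r_t$ more colors on an up-set of width $K^t$.

\begin{proposition}[General recursion] \label{prop:recursion}
For all integers $t\geq 0$ and $j\geq 1$, Builder can force a $\big(jK^t,K^t,s_j(r_t,f_t)\big)$-top.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:recursion}}

We begin with the lemma that makes nesting possible.

\begin{lemma}[From barriers to tops] \label{lemma:barriers-to-tops}
Suppose that Builder can force a $(w,u,c)$-barrier and a $(w,w,f)$-top. Then for every integer $n\geq 0$ he can force a $(w+nu,\,w,\,nc+f)$-top.
\end{lemma}

\begin{proof}
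Fix a Painter strategy and $\eps>0$. Builder maintains a board $X$, a slot $z$ and a counter $i\leq n$. With $H:=\High(z)$ and $M:=\Side(z)$, he keeps the following invariants.
\begin{enumerate}[(a)]
\item $\wid(X)\leq w+nu$, $\wid(H)\leq w$ and $\wid(M)\leq iu$.
\item All points of $M$ precede $z$ in $L_1$.
\item $\nu(M)\geq i(c-\eps)$ and $\nu(M\mid H)\leq i\eps$.
\end{enumerate}
He starts with the empty board and $i=0$. By (b), the points that follow $z$ in $L_1$ are exactly those of $H$, so $H$ is a final segment of $L_1$. If at any time $\nu(H)\geq nc+f$, then Builder stops, since by (a) he has the required top.

While $i<n$, Builder plays a $(w,u,c-\eps)$-barrier $Y$ in the slot $z$. Let $z'$ be its slot, and let $M'$ be the side of $z'$ in $Y$. By Lemma~\ref{lemma:slot}, the board still has width at most $w+nu$, we have $Y<H$, and $Y$ is incomparable to $M$. There are two cases.

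\smallskip
\emph{Absorbing.} If $\nu(M'\mid H)>\eps$, then Builder replaces $z$ by the slot that lies directly before the block $Y$ in every order. The set $M$ and the counter stay the same, and $H$ becomes $Y\cup H$. This set has width at most $w$ because $Y<H$. Since $H$ has only grown, all invariants are preserved. Moreover, $\nu(H)$ increases by at least $\nu(M'\mid H)>\eps$.

\smallskip
\emph{Blocking.} If $\nu(M'\mid H)\leq\eps$, then Builder replaces $z$ by $z'$ and increases $i$ by one. By Lemma~\ref{lemma:slot}(iii), the set $M$ becomes $M\cup M'$, and $H$ gains a subset of $Y$. The new $H$ has width at most $w$, again because $Y<H$, and the width of $M$ grows by at most $u$. This gives (a). Invariant (b) holds because $M'$ precedes $z'$ in $L_1$. As $M$ and $M'$ are incomparable, $\nu(M)$ increases by $\nu(M')\geq c-\eps$. Finally, $\nu(M\mid H)$ increases by at most $\eps$. This gives (c).

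\smallskip
The set $H$ never shrinks, and each absorbing step raises $\nu(H)$ by more than $\eps$. So after finitely many steps either Builder has stopped or $i=n$. In the second case he plays in $z$ one last board $Y$ with $\wid(Y)\leq w$ and $\nu(Y)\geq f-\eps$. By Lemma~\ref{lemma:slot} the whole board has width at most $w+nu$. The set $Y\cup H$ is a final segment of $L_1$ and has width at most $w$. A color that appears on $M\cup Y$ but not on $Y\cup H$ appears on $M$ and not on $H$. Since $M$ and $Y$ are incomparable, (c) yields
\begin{equation*}
  \nu(Y\cup H)\geq\nu(M)+\nu(Y)-\nu(M\mid H)\geq nc+f-(2n+1)\eps \enspace.
\end{equation*}
As $\eps$ was arbitrary, the lemma follows.
\end{proof}

The constant gain comes from the next lemma. A top and a bottom placed one above the other form a barrier, and Builder prepares $m$ tops with disjoint sets of colors so that one of them shares few colors with the bottom.

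\begin{lemma}[From tops to barriers] \label{lemma:tops-to-barriers}
Let $1\leq m\leq\min\{j,d-1\}$, and suppose that Builder can force an $(iu,u,s_i)$-top for each $i=j-m+1,\ldots,j$. Then he can force a $(ju,u,v)$-barrier, where
\begin{equation*}
  v:=s_j+\frac1m\sum_{i=1}^{m-1}s_{j-i} \enspace.
\end{equation*}
\end{lemma}

\begin{proof}
Fix a Painter strategy and $\eps>0$. For $k=1,\ldots,m$, Builder plays a board $P_k$ that is a $\big((j-k+1)u,\,u,\,s_{j-k+1}-\eps\big)$-top with $L_{k+1}$ in the role of $L_1$. Let $U_k$ be its final segment. Let $z_k$ be the slot of $P_k$ that lies directly before $U_k$ in $L_{k+1}$ and at the end of all other orders. The side of $z_k$ in $P_k$ is $U_k$. The board $P_1$ is played first, and for $k\geq 2$ the board $P_k$ is played in the slot $z_{k-1}$.

By Lemma~\ref{lemma:slot}, the slot in which $P_k$ is played has side $U_1\cup\cdots\cup U_{k-1}$, which has width at most $(k-1)u$. Hence $P:=P_1\cup\cdots\cup P_m$ has width at most $ju$, and the sets $U_1,\ldots,U_m$ are pairwise incomparable.

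Each $U_k$ is a final segment of $L_{k+1}$ on all of $P$. Indeed, the slots $z_1,\ldots,z_{k-1}$ lie at the end of $L_{k+1}$, so $P_k$ is placed at the end of this order. All later points of $P$ are inserted at $z_k$, which is before $U_k$.

Next, Builder plays a $(ju,u,s_j-\eps)$-bottom $Q$ after $P$ in all orders. Let $D\subseteq Q$ be its initial segment of $L_1$. Since $P<Q$, the board has width at most $ju$. By Lemma~\ref{lemma:counting} there is an index $k$ with
\begin{equation*}
  \nu(U_k\cup D)\geq\Big(1-\frac1m\Big)(s_j-\eps)+\frac1m\sum_{i=0}^{m-1}(s_{j-i}-\eps)\geq v-2\eps \enspace.
\end{equation*}

Let $z$ be the slot that lies directly after $D$ in $L_1$, directly before $U_k$ in $L_{k+1}$, and between $P$ and $Q$ in all other orders. The points of $P\setminus U_k$ precede $z$ in all orders, and the points of $Q\setminus D$ follow $z$ in all orders. The points of $U_k\cup D$ precede $z$ in $L_1$ and follow $z$ in $L_{k+1}$. Thus $\Side(z)=U_k\cup D$, and this set has width at most $u$ because $U_k<D$. We have obtained a $(ju,u,v-2\eps)$-barrier.
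\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:recursion}]
We use induction on $t$. A single point is a $(1,1,1)$-top. Together with the slot that follows it in $L_1$ and precedes it in all other orders, it is also a $(1,1,1)$-barrier. Lemma~\ref{lemma:barriers-to-tops} with $n=j-1$ therefore gives a $(j,1,j)$-top. As $s_j(1,1)=j$, this settles the case $t=0$.

Assume that the claim holds for $t$, and put $u:=K^t$ and $v_j:=v_j(r_t,f_t)$. By Lemma~\ref{lemma:tops-to-barriers}, Builder can force a $(ju,u,v_j)$-barrier for each $j=1,\ldots,K$. By Lemma~\ref{lemma:nesting} he can then force a $(Ku,Ku,f_{t+1})$-top. Now let $j\geq 1$ be arbitrary, and apply Lemma~\ref{lemma:barriers-to-tops} to this top and the $(Ku,u,v_K)$-barrier with $n:=(j-1)K$. The result is a top with parameters
\begin{equation*}
  \big(Ku+(j-1)Ku,\ Ku,\ (j-1)Kv_K+f_{t+1}\big)=\big(jK^{t+1},\ K^{t+1},\ s_j(r_{t+1},f_{t+1})\big) \enspace. \qedhere
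\end{equation*}
\end{proof}

\section{Analyzing the recursion} \label{sec:analysis}

From here on we take $K=8$.

\subsection{Lower bound via bootstrapping}

\begin{lemma}[Growth of the recursion] \label{lemma:growth}
Let $d\geq 3$, and let $\lambda_d$ be as in Table~\ref{tab:exponents}. Then $r_t\geq\lambda_d^t$ and $f_t\geq\frac12\lambda_d^t$ for all $t\geq 0$.
\end{lemma}

\begin{proof}
We first evaluate one step of the recursion at $(r,f)=(1,\frac12)$. Here $s_j=j-\frac12$, and the term with index $m$ in~\eqref{eq:v} equals
\begin{equation*}
  j-\frac12+\frac{m-1}{m}\Big(j-\frac{m+1}{2}\Big) \enspace.
\end{equation*}
For $j=1,\ldots,8$ we use $m=1,2,2,3,3,3,4,4$, respectively, replacing $m$ by $d-1$ whenever $m>d-1$. This gives the lower bounds in Table~\ref{tab:v}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l||c|c|c|c|c|c|c|c||c|}\hline
$j$ & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8 & sum \\ \hline\hline
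$d=3$ & $\frac12$ & $\frac74$ & $\frac{13}{4}$ & $\frac{19}{4}$ & $\frac{25}{4}$ & $\frac{31}{4}$ & $\frac{37}{4}$ & $\frac{43}{4}$ & $\frac{177}{4}$ \\
$d=4$ & $\frac12$ & $\frac74$ & $\frac{13}{4}$ & $\frac{29}{6}$ & $\frac{13}{2}$ & $\frac{49}{6}$ & $\frac{59}{6}$ & $\frac{23}{2}$ & $\frac{139}{3}$ \\
$d\geq 5$ & $\frac12$ & $\frac74$ & $\frac{13}{4}$ & $\frac{29}{6}$ & $\frac{13}{2}$ & $\frac{49}{6}$ & $\frac{79}{8}$ & $\frac{93}{8}$ & $\frac{93}{2}$ \\ \hline
\end{tabular}
\medskip
\caption{Lower bounds for $v_j(1,\frac12)$.} \label{tab:v}
\end{table}

In each row we read off that
\begin{equation} \label{eq:one-step}
  8\,v_8(1,\tfrac12)\geq\lambda_d \qquad\text{and}\qquad \sum_{j=1}^{8}v_j(1,\tfrac12)\geq\frac{\lambda_d}{2} \enspace.
\end{equation}

The functions $v_j$ are non-decreasing in both arguments, and $v_j(\alpha r,\alpha f)=\alpha v_j(r,f)$ for $\alpha>0$. So if $r_t\geq\alpha$ and $f_t\geq\alpha/2$, then \eqref{eq:step} and~\eqref{eq:one-step} give $r_{t+1}\geq\lambda_d\alpha$ and $f_{t+1}\geq\lambda_d\alpha/2$. The lemma follows by induction from $r_0=f_0=1$.
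\end{proof}

\begin{remark}
The gain is visible after two steps. For $d=5$ we have $r_1=100$ and $f_1=52.75$, so $f_2\geq 4650$ and hence $\val(64)\geq 4650>64^2$. For $d=2$, on the other hand, only $m=1$ is available in~\eqref{eq:v} and nothing is gained, in agreement with Theorem~\ref{thm:known-d}.
\end{remark}

\subsection{The posets have dimension two}

Builder needs more than two orders in Lemma~\ref{lemma:tops-to-barriers} only because he does not know the index $k$ in advance. In hindsight two orders are enough.

\begin{lemma}[Dimension of the boards] \label{lemma:dimension}
The tops constructed in the proof of Proposition~\ref{prop:recursion} have dimension at most two as posets.
\end{lemma}

\begin{proof}
We regard a slot $z$ as an additional point that lies above $\Low(z)$, lies below $\High(z)$, and is incomparable to $\Side(z)$. Playing $Y$ in $z$ then means substituting the poset $Y$ for the point $z$. Given realizers of size two for both posets, substituting order by order yields a realizer of the result.

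Call a top \emph{good} if its poset has a realizer $(A,B)$ in which $U$ is a final segment of $A$. Good bottoms are defined in the same way with initial segments. Call a barrier \emph{good} if its poset, including the point $z$, has a realizer $(A,B)$ in which $\Side(z)$ precedes $z$ in $A$. These notions do not refer to $L_1,\ldots,L_d$, and reversing all orders turns a good top into a good bottom. The one-point top and the one-point barrier are good. It therefore suffices to show that each of our three constructions yields a good object when its ingredients are good. For Lemma~\ref{lemma:nesting} this is immediate by substitution.

In the proof of Lemma~\ref{lemma:barriers-to-tops} we maintain a realizer $(A,B)$ of $X\cup\{z\}$ in which $M$ precedes $z$ in $A$. In an absorbing step we insert a realizer of $Y$ directly after $z$, and we do the same for the last board. In a blocking step we substitute for $z$ the realizer of $Y\cup\{z'\}$ given by the good barrier. In both cases the side of the new slot precedes it in $A$. The final segment of the resulting top is the set of points after the slot in $A$, so the top is good.

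In the proof of Lemma~\ref{lemma:tops-to-barriers}, let $k$ be the chosen index. For each $\ell=1,\ldots,m$ take a realizer $(A_\ell,B_\ell)$ of $P_\ell$ in which $U_\ell$ is a final segment of $A_\ell$ if $\ell\neq k$, and of $B_\ell$ if $\ell=k$. The latter is obtained by exchanging the two orders. Insert $z_\ell$ directly before $U_\ell$ in the order just named, and at the end of the other order. This realizes $P_\ell\cup\{z_\ell\}$. Substituting these realizers into each other and deleting $z_m$ gives a realizer $(A,B)$ of $P$. In it, $U_k$ is a final segment of $B$, because $z_1,\ldots,z_{k-1}$ lie at the end of their second orders and $z_k$ precedes $U_k$ in $B_k$. Append a realizer of $Q$ whose first order starts with $D$. Finally, insert $z$ directly after $D$ in the first order and directly before $U_k$ in the second. This shows that the barrier is good.
\end{proof}

\subsection{Putting everything together}

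By Proposition~\ref{prop:recursion} and Lemma~\ref{lemma:growth}, for all $d\geq 3$, $t\geq 0$ and $j\geq 1$,
\begin{equation} \label{eq:final}
  \text{Builder can force a } \big(j\cdot 8^t,\ 8^t,\ (j-\tfrac12)\lambda_d^t\big)\text{-top} \enspace.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:asymmetric}]
A deterministic strategy for the original game is a strategy for the game with five orders that ignores the orders. Against it, \eqref{eq:final} yields an up-set of width at most $8^t$ with at least $(j-\frac12)93^t-\eps$ colors, in a poset of width at most $j\cdot 8^t$. The number of colors is an integer, so the claim follows by taking $\eps<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realizer}]
Choose $t$ with $8^t\leq w<8^{t+1}$, so that $\lambda_d^{t+1}>w^{\log_8\lambda_d}$. Apply~\eqref{eq:final} with $j=1$ and a sufficiently small $\eps$. For every Painter strategy we obtain a fixed sequence of moves, of width at most $w$, on which the expected number of colors is at least
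\begin{equation*}
  \frac12\lambda_d^t-\eps\geq\frac{1}{2\lambda_d}\,w^{\log_8\lambda_d} \enspace.
\end{equation*}
The last statement of the theorem follows from $\lambda_d>64$ and the case $d=2$ of Theorem~\ref{thm:known-d}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
View the given strategy as a strategy for the game with five orders, and apply the previous proof with $\lambda_5=93$. By Lemma~\ref{lemma:dimension}, the resulting poset has dimension at most two.
\end{proof}

\end{document}
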